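\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\tY}{\widetilde Y}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Proj}{\operatorname{Proj}}

\begin{document}

\title{Rational quotients of Poisson subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a Poisson subvariety of a compact K\"ahler manifold $X$. We
consider the rank of the bracket on the differentials which come from the
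rational (MRC) quotient of $Y$. No assumption is made on the singularities of
$Y$ or of its symplectic foliation.

We show that this rank is the same for all $Y$, and that it is determined by
the holomorphic forms on $X$. It follows that every symplectic leaf which is
not of the smallest dimension has uniruled Zariski closure. If $X$ is a
projective space or a Fano manifold, the fibers of the rational quotient of
every Poisson subvariety are coisotropic, and the resulting bound for their
dimension is sharp.

These results are deduced from a nonvanishing theorem for twisted polyvector
fields which have a singular invariant subvariety.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The embedding problem for Poisson varieties}

A projective variety with a Poisson bracket can be embedded in many projective
spaces, but the bracket need not extend to any of them. B.~Pym asked whether
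it can extend when the variety is a compact symplectic manifold.

S.~Druel, J.~V.~Pereira, B.~Pym and F.~Touzet \cite{DPPT1} showed that it
cannot. They proved that the symplectic form of a compact leaf of a compact
K\"ahler Poisson manifold $(X,\pi)$ extends to $X$; so if $h^{2,0}(X)=0$, the
compact leaves are points.

The Poisson subvarieties which one meets in practice are the degeneracy loci
of $\pi$ and the closures of its leaves \cite{P}. They are usually singular,
and the rank of $\pi$ along them is not constant. This leads to the
{\em birational embedding problem\/}: which varieties can occur, up to
birational equivalence, as Poisson subvarieties with nonzero bracket? Can a
variety which is not uniruled occur in a projective space? We have not seen
this form of Pym's question stated as a conjecture, and the known results
answer it only under restrictions on the singularities.

\subsection{Singular subvarieties}

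For vector fields in place of bivector fields the situation is understood.
A.~Fujiki \cite{F} and D.~Lieberman \cite{L} showed that a vector field on $X$
which is killed by all holomorphic $1$-forms comes from the action of a linear
algebraic group. Hence, an invariant subvariety on which it is nonzero is
uniruled, however singular it may be. A bivector field generates no group, and
this argument is not available.

For polyvector fields there is a cohomological method, due to E.~Esteves and
S.~Kleiman \cite{EK} and developed in the K\"ahler setting in \cite{DPPT2},
\cite{DPPT3}. The result closest to ours is in \cite{DPPT3}, \S4.2. It says
that $h^{0,2r}(X)>0$ if $X$ contains a Poisson subvariety of generic rank $2r$
which is smooth of constant rank outside a subset of dimension at most $2r-2$,
and which carries there a closed positive current strongly directed by its
symplectic foliation. The current exists automatically if the subvariety has
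an open leaf.

Such currents can be produced by the integrability theorem of J.-P.~Demailly
\cite{D2}, which concerns holomorphic forms with values in the dual of a
pseudoeffective line bundle. F.~Loray, Pereira and Touzet \cite{LPT} applied
this theorem to foliations with trivial canonical class on nonsingular
varieties which are not uniruled. J.~Cao and A.~H\"oring \cite{CH} extended
Demailly's theorem to spaces with klt singularities. The singularities of a
Poisson subvariety, however, need not be klt or even normal.

\subsection{The rank on the rational quotient}

Let $f:\tY\dashrightarrow B$ be the rational quotient of a resolution of a
Poisson subvariety $Y\subset X$: the general fiber of $f$ is rationally
connected and $B$ is not uniruled. We denote by $\rho(Y)$ the rank, at a
general point of $Y$, of the restriction of $\pi$ to $f^*\Omega^1_B$.

If $Y$ is not uniruled, $\rho(Y)$ is the generic rank of $\pi$ on $Y$. At the
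other extreme, $\rho(Y)=0$ means that the general fibers of $f$ are
coisotropic.

\subsection{Almost regular forms}

Contracting a power of $\pi$ with the pullback of a volume form of $B$, we
obtain a twisted form to which one would like to apply Demailly's theorem.
This form may have poles, since bivector fields do not lift to resolutions.

Hamiltonian vector fields do lift. As a consequence, the poles disappear when
the form is multiplied by sufficiently many differentials of functions
{\em on $X$}. We call such forms {\em almost regular\/} (see
Definition~\ref{def:ar}). If Demailly's integration by parts is performed with
the degenerate metric pulled back from $X$, then each of the integrands
contains the required number of these differentials.

\subsection{The main results}

We show (see Theorem~\ref{thm:poisson}) that $\rho(Y)=\rho(X)$ for every
Poisson subvariety $Y$ of a compact K\"ahler manifold $X$, and that the rank
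of $\pi$ is at least $\rho(X)$ at every point. Hence, a Poisson subvariety
which is not uniruled lies in the locus of minimal rank
(Corollary~\ref{cor:leaves}).

In a projective space, or in any $X$ with $h^{2,0}(X)=0$, a Poisson subvariety
of generic rank $2r$ is covered by rationally connected subvarieties of
dimension at least $r$ (Corollary~\ref{cor:fano}). This bound is sharp
(Proposition~\ref{prop:sharp}). Conversely, every ruled projective variety of
dimension at least two occurs birationally in a projective space
(Proposition~\ref{prop:ruled}). For surfaces this is a complete answer to the
birational embedding problem; in higher dimensions we do not decide which of
the uniruled varieties that are not ruled can occur.

The Jacobi identity plays no role in the proof. We obtain the same statement
for polyvector fields of any degree (Theorem~\ref{thm:equiv}), as a
consequence of a nonvanishing theorem for twisted polyvector fields
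(Theorem~\ref{thm:main}).

\subsection{Plan of the paper}

Section~\ref{sec:prelim} collects the known results which we use.

In Section~\ref{sec:ar} we define almost regular forms and extend Demailly's
estimate to them.

Sections \ref{sec:main} and~\ref{sec:untwisted} treat twisted and untwisted
polyvector fields, respectively.

In Section~\ref{sec:poisson} we return to Poisson subvarieties and give the
examples.

\section{Resolutions, rational quotients and singular metrics}
\label{sec:prelim}

\subsection{General notation}

Everywhere below, $X$ is a connected compact K\"ahler manifold with a K\"ahler
form $\theta$, and $Y\subset X$ is a {\em subvariety}, i.e., a reduced and
irreducible closed analytic subspace, of dimension $n$. We often denote a form
or a line bundle on $X$ and its pullback by the same letter.

The contraction with a $p$-vector is normalized by
$\iota_{u_1\wedge\dots\wedge u_p}=\iota_{u_p}\cdots\iota_{u_1}$.
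Let $\cL$ be a line bundle on $X$ and let
$\xi\in H^0(X,\bigwedge^pT_X\otimes\cL)$, $p\ge1$. Since $\xi$ is holomorphic,
the $\cL$-valued $(0,p)$-form $\iota_\xi\theta^p$ is $\dbar$-closed, and it
has a Dolbeault class
\[
[\iota_\xi\theta^p]\in H^p(X,\cL)\ .
\]
This is the class studied in \cite{EK}, \cite{DPPT1} and \cite{DPPT3}.

We say that $Y$ is {\em invariant\/} under $\xi$ if
$\xi(y)\in\bigwedge^pT_yY\otimes\cL_y$ at every smooth point $y$ of $Y$. In
this case, for a local trivialization of $\cL$ and local holomorphic functions
$x_1,\dots,x_{p-1}$ on $X$, the holomorphic vector field
\begin{equation}
\label{eqn:ham}
g\longmapsto\iota_\xi(dx_1\wedge\dots\wedge dx_{p-1}\wedge dg)
\end{equation}
is tangent to $Y$ at its smooth points, and hence, preserves the ideal of $Y$.

\subsection{The canonical resolution}
\label{subsec:res}

We denote by $\nu:\tY\to Y$ the canonical embedded resolution \cite{BM}. The
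manifold $\tY$ is the strict transform of $Y$ under a sequence of blowings-up
of $X$ with smooth centers, so it is compact and K\"ahler. The centers are
preserved by all local automorphisms of the pair $(X,Y)$.

In particular, they are preserved by the local flow of any vector field which
is defined on an open set $V\subset X$ and preserves the ideal of $Y$. Such a
vector field is therefore tangent to each successive center, and {\em it lifts
to a holomorphic vector field on $\nu^{-1}(V\cap Y)$}.

We fix a dense Zariski open set $U\subset\tY$ which $\nu$ maps isomorphically
onto an open subset of the smooth locus of $Y$. The form $\theta$ is smooth,
closed and semipositive on $\tY$, and it is K\"ahler on $U$. All pointwise
norms on $U$ are taken with respect to $\theta$.

\subsection{The rational quotient}
\label{subsec:mrc}

There is an almost holomorphic dominant map $f:\tY\dashrightarrow B$ onto a
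compact K\"ahler manifold, unique up to bimeromorphic equivalence, whose
general fiber is rationally connected and whose base is not uniruled
(\cite{Ca}, \cite{KMM}, \cite{GHS}). We call it the rational quotient of $Y$.
Its general fiber has no nonzero holomorphic forms of positive degree, and $Y$
is uniruled if and only if $\dim B<n$.

If $\dim B>0$, the canonical bundle $K_B$ is pseudoeffective, i.e., it has a
singular metric with plurisubharmonic local weights. This is proved in
\cite{BDPP} for projective manifolds and in \cite{O}, Theorem~1.1, for
K\"ahler ones. (If $Y$ is projective, \cite{O} is not needed.)

\begin{lemma}
\label{lem:tau}
Let $b=\dim B>0$. There are a pseudoeffective line bundle $\cN$ on $\tY$ and
a section $\tau\in H^0(\tY,\Omega^b_{\tY}\otimes\cN^{-1})$ which, at a general
point, spans the line $f^*\Omega^b_B$.
\end{lemma}

\begin{proof}
Let $\mu:Y'\to\tY$ be a smooth modification such that $f'=f\mu$ is
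holomorphic, and let $\cN=(\mu_*f'^*K_B)^{**}$. Its class
$\mu_*c_1(f'^*K_B)$ is pseudoeffective. The differential of $f'$ gives a map
$\cN\to\Omega^b_{\tY}$ outside a subset of codimension at least two, and this
map extends by Hartogs' theorem.
\end{proof}

\subsection{Regularization of metrics}
\label{subsec:reg}

Let $\cM$ be a pseudoeffective line bundle on $\tY$. We describe a metric on
$\cM$ by its local weights $\varphi$, so that a local frame has square norm
$e^{-\varphi}$, and we fix a singular metric whose weights $\varphi$ are
plurisubharmonic. Let $\omega$ be a K\"ahler form on $\tY$.

By Demailly's regularization theorem (\cite{D1}, Main Theorem~1.1, with $c$
larger than all the Lelong numbers), there are smooth metrics on $\cM$ whose
weights $\varphi_k$ decrease to $\varphi$ and satisfy
\begin{equation}
\label{eqn:reg}
i\partial\dbar\varphi_k\ge-\lambda_k\omega\ ,
\end{equation}
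where the $\lambda_k$ are uniformly bounded nonnegative continuous functions
which tend to zero almost everywhere.

\subsection{Three pointwise identities}

\begin{lemma}
\label{lem:linalg}
Let $\theta$ be the K\"ahler form of a Hermitian vector space of dimension
$n$, and let $\xi$ be a $p$-vector of type $(p,0)$, $1\le p\le n$. There are
constants $c>0$ and $c',c''\ne0$, depending only on $n$ and on the degrees,
such that:
\begin{itemize}
\item[(a)]
$i^{s^2}u\wedge\overline u\wedge\theta^{n-s}=c\,|u|^2\theta^n$ for every
$(s,0)$-form $u$;
\item[(b)]
$\iota_\xi\theta^p\wedge\eta\wedge\theta^{n-p}=c'(\iota_\xi\eta)\,\theta^n$
for every $(p,0)$-form $\eta$;
\item[(c)]
$\iota_\xi\theta^p\wedge\tau\wedge\overline{\iota_\xi\tau}\wedge\theta^{n-b}
=c''\,|\iota_\xi\tau|^2\theta^n$ for every decomposable $(b,0)$-form $\tau$,
$b\ge p$.
\end{itemize}
\end{lemma}

\begin{proof}
In unitary coordinates $\theta^p$ is a nonzero constant times
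$\sum_{|I|=p}dz_I\wedge d\overline z_I$. So if $\xi=\sum\xi_I\partial_I$, then
$\iota_\xi\theta^p$ is the same constant times $\sum\xi_I\,d\overline z_I$.
For $|I|=|K|=s$ the product
$i^{s^2}dz_I\wedge d\overline z_K\wedge\theta^{n-s}$ is zero if $I\ne K$, and
is a fixed positive multiple of $\theta^n$ if $I=K$. This gives (a) and (b).

For (c) choose the coordinates so that $\tau=t\,dz_{[b]}$, where
$[b]=\{1,\dots,b\}$. The only term of $\theta^{n-b}$ which is not killed by
$\tau$ is a multiple of $\prod_{l>b}dz_l\wedge d\overline z_l$. Hence, only
the multi-indices $I\subset[b]$ contribute to the left hand side. For such
$I$ we have $dz_I\wedge\iota_\xi\tau=t\,\xi_I\,dz_{[b]}$. The left hand side
is therefore a fixed nonzero multiple of
$|t|^2\sum_{I\subset[b]}|\xi_I|^2\,\theta^n$, and so is
$|\iota_\xi\tau|^2\theta^n$.
\end{proof}

\section{Almost regular forms}
\label{sec:ar}

In this section we single out a class of forms on $U$ which may have poles on
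$\tY$, but for which integration by parts against powers of $\theta$ produces
no boundary terms.

\subsection{The definition of almost regularity}

\begin{defn}
\label{def:ar}
Let $\cM$ be a line bundle on $\tY$, let $0\le a<n$, and put $j=n-a-1$. A
holomorphic section $\sigma$ of $\Omega^a_U\otimes\cM^{-1}$ is
{\em almost regular\/} if, for every open set $V\subset X$ and every
holomorphic $j$-form $\beta$ on $V$, the $(n-1)$-form $\sigma\wedge\nu^*\beta$
extends holomorphically to $\nu^{-1}(V\cap Y)$.
\end{defn}

Locally, a smooth form on $X$ is a combination of the forms
$dx_J\wedge d\overline x_K$ with smooth coefficients. Thus, for an almost
regular $\sigma$ written in a local frame of $\cM$, and for a smooth form
$\gamma$ on $X$:
\begin{equation}
\label{eqn:smooth}
\begin{aligned}
&\overline\sigma\wedge\gamma
&&\text{extends smoothly to $\tY$ if $\gamma$ has type $(s,j)$, for any $s$;}\\
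&\sigma\wedge\overline\sigma\wedge\gamma
&&\text{extends smoothly to $\tY$ if $\gamma$ has type $(j,j)$.}
\end{aligned}
\end{equation}

\subsection{Construction of almost regular forms}

\begin{prop}
\label{prop:contraction}
Suppose that $Y$ is invariant under
$\xi\in H^0(X,\bigwedge^pT_X\otimes\cL)$. Let $\cN$ be a line bundle on $\tY$
and $\tau\in H^0(\tY,\Omega^b_{\tY}\otimes\cN^{-1})$, where $p\le b\le n$.
Put $\cM=\cN\otimes\cL^{-1}$. Then the section $\sigma=\iota_\xi\tau$ of
$\Omega_U^{b-p}\otimes\cM^{-1}$ is almost regular.
\end{prop}

\begin{proof}
The question is local, and we trivialize $\cL$ and $\cN$. Here $j=n-b+p-1$,
and we may assume that $\beta=dx_1\wedge\dots\wedge dx_j$ where the $x_l$ are
local holomorphic functions on $X$. An $(n-1)$-form is holomorphic if its
products with the differentials of all local coordinates are. So it is enough
to show that $\sigma\wedge\beta\wedge dw$ extends holomorphically for every
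local holomorphic function $w$ on $\tY$.

If the degrees of two holomorphic forms $\alpha$, $\alpha'$ on $U$ add up to
$n+1$, then $\alpha\wedge\alpha'=0$, and hence,
$\iota_u\alpha\wedge\alpha'=\pm\alpha\wedge\iota_u\alpha'$ for every tangent
vector $u$. The sign depends only on the degrees. Applying this $p$ times, we
obtain on $U$
\[
\iota_\xi\tau\wedge\beta\wedge dw=\pm\tau\wedge\iota_\xi(\beta\wedge dw)\ .
\]
The form $\iota_\xi(\beta\wedge dw)$ is a combination of products of the
holomorphic forms $dx_l$ and $dw$. Up to sign, its coefficients are of two
kinds:
\[
\iota_\xi(dx_I),\quad|I|=p;\qquad\qquad
\iota_\xi(dx_K\wedge dw),\quad|K|=p-1\ .
\]
A coefficient of the first kind is the pullback of a holomorphic function on
$X$. A coefficient of the second kind is the derivative of $w$ along a vector
field of the form \eqref{eqn:ham}. By \S\ref{subsec:res} this vector field
lifts to $\tY$, so the coefficient is holomorphic as well.
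\end{proof}

\subsection{Demailly's estimate}

Suppose that $\cM$ is pseudoeffective, and let $\varphi_k$ be as in
\S\ref{subsec:reg}. For a holomorphic form $\sigma$ with values in $\cM^{-1}$
we put, in a local frame,
\[
D_k\sigma=\partial\sigma+\partial\varphi_k\wedge\sigma\ .
\]
This is the Chern connection of $\cM^{-1}$ applied to $\sigma$, and it
satisfies
\begin{equation}
\label{eqn:dbar}
\dbar(e^{\varphi_k}\overline\sigma)=e^{\varphi_k}\overline{D_k\sigma}\ .
\end{equation}
The next proof is the computation of \cite{D2}; the point is that it remains
valid for almost regular forms and for the degenerate metric $\theta$.

\begin{prop}
\label{prop:estimate}
If $\sigma$ is almost regular and $\cM$ is pseudoeffective, then the integrals
\[
E_k=\int_U|D_k\sigma|^2e^{\varphi_k}\,\theta^n
\]
are finite and tend to zero.
\end{prop}

\begin{proof}
Let $a$ be the degree of $\sigma$ and $j=n-a-1$. The form
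$S_k=i^{a^2}e^{\varphi_k}\sigma\wedge\overline\sigma$ on $U$ does not depend
on the frame. Since $\sigma$ is holomorphic, \eqref{eqn:dbar} gives
$\dbar S_k=(-1)^ai^{a^2}e^{\varphi_k}\sigma\wedge\overline{D_k\sigma}$.
Differentiating once more, we get
\begin{equation}
\label{eqn:bochner}
i\partial\dbar S_k=
i^{(a+1)^2}e^{\varphi_k}D_k\sigma\wedge\overline{D_k\sigma}
+i\partial\dbar\varphi_k\wedge S_k\ .
\end{equation}

By \eqref{eqn:smooth}, $S_k\wedge\theta^j$ extends to a smooth
$(n-1,n-1)$-form on the compact manifold $\tY$. Hence,
$\int_{\tY}i\partial\dbar(S_k\wedge\theta^j)=0$. We multiply
\eqref{eqn:bochner} by the closed form $\theta^j$ and integrate over $U$,
whose complement has measure zero. The left hand side and the last term are
smooth on $\tY$, so the remaining term is integrable. By
Lemma~\ref{lem:linalg}(a),
\[
c\,E_k=-\int_{\tY}i\partial\dbar\varphi_k\wedge S_k\wedge\theta^j\ .
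\]
The product of $S_k$ with $n-a$ semipositive $(1,1)$-forms is nonnegative.
Therefore \eqref{eqn:reg} and the inequality $\varphi_k\le\varphi_1$ yield
\[
c\,E_k\le\int_{\tY}\lambda_k\,\omega\wedge S_k\wedge\theta^j
\le\int_{\tY}\lambda_k\,\omega\wedge S_1\wedge\theta^j\ .
\]
The last integral tends to zero by dominated convergence.
\end{proof}

\section{Pseudoeffectivity on an invariant subvariety implies nonvanishing}
\label{sec:main}

\subsection{The nonvanishing theorem}

\begin{thm}
\label{thm:main}
Suppose that $Y$ is invariant under
$\xi\in H^0(X,\bigwedge^pT_X\otimes\cL)$. Let $\cN$ be a line bundle on $\tY$
and $\tau\in H^0(\tY,\Omega^b_{\tY}\otimes\cN^{-1})$. Assume that
\begin{itemize}
\item[(i)] $\cN\otimes\cL^{-1}$ is pseudoeffective on $\tY$;
\item[(ii)] $\tau$ is decomposable at a general point;
\item[(iii)] $\iota_\xi\tau$ is not identically zero on $U$.
\end{itemize}
Then $[\iota_\xi\theta^p]\ne0$ in $H^p(X,\cL)$.
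\end{thm}

\begin{proof}
By (iii) we have $p\le b\le n$. Put $\cM=\cN\otimes\cL^{-1}$ and
$\sigma=\iota_\xi\tau$. By Proposition~\ref{prop:contraction}, $\sigma$ is
almost regular, with $j=n-b+p-1$. We keep the notation $\varphi$, $\varphi_k$
and $E_k$ of \S\ref{subsec:reg} and Proposition~\ref{prop:estimate}.

Suppose that $\iota_\xi\theta^p=\dbar Q$, where $Q$ is a smooth $\cL$-valued
$(0,p-1)$-form on $X$. Consider the form
\[
R_k=Q\wedge\tau\wedge e^{\varphi_k}\overline\sigma\wedge\theta^{n-b}
\]
on $U$. Its first three factors take values in $\cL$, $\cN^{-1}$ and $\cM$,
respectively, so $R_k$ is a scalar form, of type $(n,n-1)$. The form
$Q\wedge\theta^{n-b}$ is defined on $X$ and has type $(n-b,j)$. By
\eqref{eqn:smooth}, $R_k$ extends smoothly to $\tY$, and hence,
\begin{equation}
\label{eqn:stokes}
\int_U\dbar R_k=0\ .
\end{equation}

Since $\tau$ is holomorphic and $\theta$ is closed, \eqref{eqn:dbar} gives
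\[
\dbar R_k=
\iota_\xi\theta^p\wedge\tau\wedge e^{\varphi_k}\overline\sigma
\wedge\theta^{n-b}
\pm Q\wedge\tau\wedge e^{\varphi_k}\overline{D_k\sigma}\wedge\theta^{n-b}\ .
\]
As $\xi$ is tangent to $U$, the contraction with $\xi$ commutes with the
restriction of forms to $U$. So by (ii) and Lemma~\ref{lem:linalg}(c) the
first term equals $c''|\sigma|^2e^{\varphi_k}\theta^n$.

To estimate the second term, fix a smooth metric on $\cL$ with local weights
$\psi$; then $\varphi_k+\psi$ are the weights of a metric on $\cN$. The norm
of $Q$ is bounded on $X$, and it does not increase under the restriction to
$U$. By Lemma~\ref{lem:linalg}(a),
\[
c\int_U|\tau|^2e^{\varphi_k+\psi}\theta^n\le
\int_{\tY}i^{b^2}e^{\varphi_1+\psi}\tau\wedge\overline\tau\wedge\theta^{n-b}
<\infty\ .
\]
By the Cauchy--Schwarz inequality the second term is integrable, and the
absolute value of its integral is at most $CE_k^{1/2}$, where $C$ does not
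depend on $k$.

Now \eqref{eqn:stokes} and the inequality $\varphi\le\varphi_k$ show that
\[
|c''|\int_U|\sigma|^2e^{\varphi}\theta^n\le
|c''|\int_U|\sigma|^2e^{\varphi_k}\theta^n\le CE_k^{1/2}\ .
\]
The right hand side tends to zero by Proposition~\ref{prop:estimate}. Since
$e^\varphi>0$ almost everywhere, we get $\sigma=0$, contrary to (iii).
\end{proof}

\begin{cor}
Let $\xi\in H^0(\bbP^N,\bigwedge^pT_{\bbP^N}(m))$, where $0<p<N$, and let $Y$
be an invariant subvariety on which $\xi$ does not vanish identically. Then
$K_{\tY}\otimes\nu^*\cO_Y(-m)$ is not pseudoeffective.
\end{cor}

\begin{proof}
Take $\cN=K_{\tY}$ with the tautological section $\tau$. Conditions (ii) and
(iii) hold, whereas $H^p(\bbP^N,\cO(m))=0$.
\end{proof}

\section{The untwisted case}
\label{sec:untwisted}

When $\cL$ is trivial, the rational quotient supplies the form $\tau$, and
Theorem~\ref{thm:main} has a converse.

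\subsection{Polyvector fields and holomorphic forms}

\begin{thm}
\label{thm:equiv}
Let $\xi\in H^0(X,\bigwedge^pT_X)$, $p\ge1$, and let $Y$ be an invariant
subvariety with rational quotient $f:\tY\dashrightarrow B$. The following
conditions are equivalent:
\begin{itemize}
\item[(i)]
the restriction of $\xi$ to $f^*\Omega^p_B$ is nonzero at a general point of
$Y$;
\item[(ii)]
$[\iota_\xi\theta^p]\ne0$ in $H^p(X,\cO_X)$;
\item[(iii)]
there is a holomorphic $p$-form $\eta$ on $X$ with $\iota_\xi\eta=1$;
\item[(iv)]
there is a holomorphic $p$-form $\eta$ on $\tY$ such that $\iota_\xi\eta$ is
not identically zero on $U$.
\end{itemize}
In particular, {\rm(i)} holds either for all invariant subvarieties or for
none of them.
\end{thm}

\begin{proof}
Assume (i), and take $\cN$ and $\tau$ from Lemma~\ref{lem:tau}. At a general
point $\tau$ is the pullback of a nonzero form $\tau_B$ of top degree on $B$.
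So it is decomposable, and
$\iota_\xi\tau=f^*(\iota_{f_*\xi}\tau_B)$ is nonzero at this point.
Theorem~\ref{thm:main} gives (ii).

Assume (ii), and let $N=\dim X$. As in \cite{DPPT1}, we use Hodge symmetry:
the class of $\iota_\xi\theta^p$ is represented by $\overline\eta$ for a
nonzero holomorphic $p$-form $\eta$ on $X$. By Stokes' theorem and
Lemma~\ref{lem:linalg}(a),(b),
\[
c'\int_X(\iota_\xi\eta)\,\theta^N=
\int_X\iota_\xi\theta^p\wedge\eta\wedge\theta^{N-p}=
\int_X\overline\eta\wedge\eta\wedge\theta^{N-p}\ne0\ .
\]
The holomorphic function $\iota_\xi\eta$ on $X$ is therefore a nonzero
constant. This gives (iii).

Condition (iii) implies (iv) by pullback, since $\xi$ is tangent to $U$.

Assume (iv), and let $\Phi$ be a general fiber of $f$. The bundle
$\Omega^p_{\tY}|_\Phi$ has a filtration with graded pieces
$\Omega^s_\Phi\otimes(f^*\Omega_B^{p-s})|_\Phi$, $0\le s\le p$, in which the
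piece with $s=0$ is a subbundle. The second factors are trivial bundles and
$H^0(\Phi,\Omega^s_\Phi)=0$ for $s>0$. Hence, along $\Phi$ the form $\eta$ is
a section of $f^*\Omega^p_B$, and (i) follows.
\end{proof}

\section{An application to Poisson subvarieties}
\label{sec:poisson}

In this section $\pi$ is a holomorphic Poisson structure on $X$. A Poisson
subvariety is a subvariety invariant under $\pi$. We denote by $\rk Y$ the
rank of $\pi$ at a general point of $Y$ and, as in the Introduction, by
$\rho(Y)$ the rank of its restriction to $f^*\Omega^1_B$.

The irreducible components of the degeneracy loci of $\pi$ are Poisson
subvarieties \cite{P}. So is the Zariski closure $Y$ of a symplectic leaf.
Indeed, the points of $Y$ at which the Hamiltonian vector fields of all local
equations of $Y$ vanish form a closed analytic subset, and this subset
contains the leaf.

\subsection{The rank on the rational quotient is constant}

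\begin{thm}
\label{thm:poisson}
For every Poisson subvariety $Y\subset X$ we have $\rho(Y)=\rho(X)$. This
number is the largest $2s$ such that $\iota_{\pi^s}\eta=1$ for some
holomorphic $2s$-form $\eta$ on $X$. The rank of $\pi$ is at least $\rho(X)$
at every point of $X$, and the base $B$ of the rational quotient of $Y$
satisfies
\begin{equation}
\label{eqn:bound}
\dim Y-\dim B\ge\tfrac12\bigl(\rk Y-\rho(X)\bigr)\ .
\end{equation}
\end{thm}

\begin{proof}
For $s\ge1$ the subvariety $Y$ is invariant under $\pi^s$, and the inequality
$\rho(Y)\ge2s$ is condition (i) of Theorem~\ref{thm:equiv} for $\xi=\pi^s$. It
is equivalent to condition (iii), which does not involve $Y$. This proves the
first two assertions.

If $\iota_{\pi^s}\eta=1$, then $\pi^s$ has no zeros, which gives the third
assertion. Finally, the restriction of a skew form to a subspace of
codimension $l$ lowers its rank by at most $2l$. Applying this to
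$f^*\Omega^1_B\subset\Omega^1_U$, we obtain \eqref{eqn:bound}.
\end{proof}

\begin{cor}
\label{cor:leaves}
If a Poisson subvariety $Y$ is not uniruled, then at every point of $Y$ the
rank of $\pi$ equals its minimum on $X$. In particular, the Zariski closure of
a symplectic leaf which is not of the smallest dimension is uniruled.
\end{cor}

\begin{proof}
We have $\rk Y=\rho(Y)=\rho(X)$. The rank of $\pi$ is at most $\rk Y$ along
$Y$, and it is at least $\rho(X)$ everywhere.
\end{proof}

For a leaf which is open in its closure, this corollary can also be deduced
from the arguments of \cite{DPPT3}.

\begin{cor}
\label{cor:fano}
Suppose that $h^{2,0}(X)=0$ (e.g., $X$ is a projective space or a Fano
manifold), or that $\pi$ has a zero. Then for every Poisson subvariety $Y$,
any two meromorphic functions on $Y$ which come from $B$ have zero bracket,
and
\[
\dim Y-\dim B\ge\tfrac12\rk Y\ .
\]
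In particular, $Y$ is uniruled unless its bracket is zero.
\end{cor}

\begin{proof}
In both cases there is no holomorphic $2$-form $\eta$ with $\iota_\pi\eta=1$.
By Theorem~\ref{thm:equiv} we have $\rho(Y)=\rho(X)=0$, and
\eqref{eqn:bound} applies.
\end{proof}

\subsection{Examples}

A Poisson bivector with homogeneous quadratic coefficients on $\bbC^{N+1}$
induces a Poisson structure on $\bbP^N$, and a homogeneous prime Poisson ideal
other than the irrelevant one defines a Poisson subvariety.

\begin{prop}
\label{prop:sharp}
Let $n$, $r$ and $b$ be nonnegative integers with $2r\le n$. A Poisson
subvariety $Y$ of a Fano manifold with $\dim Y=n$, $\rk Y=2r$ and $\dim B=b$
exists if and only if $n-b\ge r$.
\end{prop}

\begin{proof}
The inequality is necessary by Corollary~\ref{cor:fano}.

Let $C\subset\bbP^2$ be a smooth cubic with equation $F(x_0,x_1,x_2)=0$. The
Jacobian bracket
\[
\{g,h\}=\frac{dg\wedge dh\wedge dF\wedge dx_0}
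{dx_1\wedge dx_2\wedge dx_3\wedge dx_0}
\]
on $\bbC^4$ is quadratic, and $F$ is a Casimir function. Hence, the cone
$S\subset\bbP^3$ over $C$ is a Poisson subvariety. In the chart $x_0=1$ the
bracket is nonzero at the smooth points of $S$. The rational quotient of $S$
is $C$.

Put $s=\min(r,b)$, and let
\[
Y=S^{\,s}\times(\bbP^2)^{r-s}\times C^{\,b-s}\times(\bbP^1)^{n-2r-b+s}\ .
\]
The last exponent is nonnegative by our assumptions. We give the second group
of factors nonzero Poisson structures, and we give the ambient spaces of the
last two groups the zero structure. Then $Y$ is a Poisson subvariety of a
product of projective spaces, of dimension $n$ and rank $2r$, and its rational
quotient is $C^{\,b}$.
\end{proof}

\begin{prop}
\label{prop:ruled}
Let $Y_0$ be a projective variety of positive dimension. Then
$Y_0\times\bbP^1$ is birational to a Poisson subvariety, with nonzero bracket,
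of a projective space. Consequently, a projective surface is birational to
such a subvariety if and only if it is birationally ruled.
\end{prop}

\begin{proof}
Write $Y_0=\Proj A$, where $A$ is a graded domain generated in degree one, and
let $0\ne x\in A_1$. Take a nonzero derivation of $\bbC(Y_0)$, and extend it
to $\bbC(Y_0)[x,x^{-1}]$ so that it kills $x$. Multiplying it by a suitable
homogeneous element of $A$, we obtain a derivation $\delta$ of $A$ of some
degree $k\ge1$ which is nonzero on $\bbC(Y_0)$. Replacing $A$ by its $k$-th
Veronese subring and $x$ by $x^k$, we may assume that $k=1$.

Present $A$ as a quotient of $\bbC[x_0,\dots,x_m]$, and lift $\delta$ to a
vector field with quadratic coefficients. Let $z$ be a new variable. The
bivector $\partial_z\wedge\delta$ on $\bbC^{m+2}$ is quadratic, and it is
Poisson because the two vector fields commute. Both of them preserve the ideal
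of the cone $Y\subset\bbP^{m+1}$ over $Y_0$. So $Y$ is a Poisson subvariety
birational to $Y_0\times\bbP^1$. Its bracket is nonzero, since
$\{z/x,g\}=\delta(g)/x$ for $g\in\bbC(Y_0)$.

The last assertion now follows from Corollary~\ref{cor:fano}, as a uniruled
complex projective surface is birationally ruled.
\end{proof}

\subsection{Remarks on the scope of the results}

Although $Y$ may be arbitrarily singular, the smoothness of $X$ cannot be
dropped from Theorem~\ref{thm:poisson}. The quotient of an abelian surface by
$\pm1$ is a Poisson variety with $\rho=2$, and each of its sixteen nodes is a
Poisson subvariety with $\rho=0$.

For a Fano manifold, Corollary~\ref{cor:fano} restricts the birational type of
the components of the degeneracy loci. It does not bound their dimensions from
below. In particular, it does not prove the conjecture of A.~Bondal \cite{B}
that the locus of rank at most $2k$ has dimension at least $2k+1$ whenever
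$2k<\dim X$; see \cite{DPPT3} for the known cases.

\end{document}
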